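\documentclass[preprint,nofootinbib]{revtex4}
\usepackage{amsmath,amssymb}
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\ev}[1]{\langle #1\rangle}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\eV}{\ \mathrm{eV}}

\begin{document}

\title{Can the Weight of the Vacuum Test Quantum Mechanics?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Georg and Rosenzweig added a logarithmic nonlinearity to the Schr\"odinger equation of the inflaton modes. For a comoving nonlinear parameter they quoted the limit $b\leq3\times10^{-37}$ eV from the primordial power spectrum. We show that the same equation gives the vacuum of a massive field a time dependent energy density, which no cosmological constant can absorb. We obtain this density for arbitrary mode wavefunctions, with an explicit error bound and without expanding in $b$. Suppose the nonlinear term acts up to momenta at least as large as the mass $m$ of the field, and that no other component is tuned to cancel it. Baryon acoustic oscillation data then require $|b|\leq10^{-35}\,(\mathrm{GeV}/m)^3$ eV. For the Starobinsky inflaton this is $4\times10^{-76}$ eV, an improvement of 39 orders of magnitude. A constant $b$ instead screens Newtonian gravity, provided the nonlinear equation holds on static slices, and planetary data give $b\lesssim2\times10^{-60}$ eV.
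\end{abstract}

\maketitle

\section{Introduction}

The superposition principle is believed to be exact, and the way to test such a belief is to bound the parameters of a theory that violates it \cite{Weinberg,BBM}. Georg and Rosenzweig \cite{GR} brought cosmology to this task. They let each mode of the inflaton obey a nonlinear Schr\"odinger equation, found a distortion of the primordial power spectrum, and used its absence to limit the nonlinearity. We know of no later improvement of their limit.

The power spectrum samples only modes of cosmological wavelength. The equation that produces it also governs all the shorter modes, and it goes on governing them after inflation ends. Each of these modes is disturbed very little, but there are a great many of them and they all gravitate. In this paper we calculate their combined effect and find that it gives a far more sensitive test of the same model.

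The strategy has precedents. Tanaka \cite{Tanaka} and Starobinsky \cite{Star01} used backreaction to restrict trans-Planckian modifications of inflation, and Starobinsky stressed that such modifications must still operate today. Collins et al.\ \cite{Collins} showed that short distance modes can magnify the effects of a preferred frame. The effect found here does not rely on particle creation. It is a shift of the vacuum itself, of first order in the nonlinearity.

We consider a free, minimally coupled scalar $\phi$ of mass $m$ in a flat universe with scale factor $a$, and set $a=1$ today. Our main example is the inflaton, which now sits at the minimum of its potential. We write $v=a\phi$ and expand in real Fourier modes in a box of comoving volume $\cV$. The classical action is
\be\label{eq:action}
\frac12\int\dd\tau\sum_k\left[(v_k')^2-\left(\omega^2-\frac{a''}{a}\right)v_k^2\right],
\qquad \omega^2=k^2+m^2a^2 .
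\ee
This is the action of \cite{GR} with the mass term restored. A prime is a derivative in conformal time $\tau$, $\cH=a'/a$, $\hbar=c=1$, and $M=2.435\times10^{18}$ GeV is the reduced Planck mass.

\section{Nonlinear Quantum Mechanics and Gravity}

The nonlinearity of Bialynicki-Birula and Mycielski \cite{BBM} is singled out by the fact that noninteracting systems in a product state evolve independently. Its strength is an energy $b$, which neutron diffraction limits to $b<3.3\times10^{-15}$ eV \cite{GKZ}. Cold atom tests are discussed in \cite{Vowe,Zeng}. The causal nonlinear theory of \cite{KR} is a different model, to which our limits do not apply.

As in \cite{GR}, each mode has a normalized wavefunction obeying
\be\label{eq:nlse}
i\partial_\tau\Psi=\left[\frac12\hat p^2+\frac12\left(\omega^2-\frac{a''}{a}\right)v^2-b_k\ln\left(d|\Psi|^2\right)\right]\Psi,
\qquad \hat p=-i\partial_v .
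\ee
The constant $d$ affects only the phase. In \cite{GR}, $b_k=b$ for every mode at all times. The parameter is comoving: its physical value is $b/a$, so $b$ is also its value today.

The power spectrum fit of \cite{GR} gives $b/k_*\leq10^{-3}$, with $k_*=0.05\ \mathrm{Mpc}^{-1}=3.2\times10^{-31}$ eV. The quoted limit of $3\times10^{-37}$ eV includes a further redshift factor of $10^{-3}$. Since the Planck pivot already refers to $a=1$ today, we read the fit as $b\leq3\times10^{-34}$ eV. We nevertheless compare our results with the stronger, quoted figure.

The mode sums below would diverge with $b_k=b$. We therefore require less than \cite{GR} and switch the nonlinearity off at high momentum,
\be\label{eq:cut}
b_k=b\,f\!\left(\frac{k}{\Lambda a^{\kappa}}\right),\qquad 0\leq\kappa\leq1,\qquad m\leq\Lambda\leq M .
\ee
Here $f$ is any smooth nonincreasing function with $f=1$ on $[0,1]$ and $f=0$ beyond $2$. The cutoff is comoving for $\kappa=0$ and physical for $\kappa=1$. The condition $\Lambda\geq m$ is modest. In the Starobinsky model \cite{Star80}, $m\simeq3\times10^{13}$ GeV and the inflationary Hubble rate is about $m/2$. A calculation that starts deep inside the horizon thus already uses Eq.~(\ref{eq:nlse}) at physical momenta above $m$.

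We make no Gaussian ansatz. We assume only that $\Psi$ is regular enough to differentiate the finite quantities
\be
X=\ev{v^2},\quad Y=\tfrac12\ev{v\hat p+\hat pv},\quad P=\ev{\hat p^2},\quad
S=-\int\dd v\,|\Psi|^2\ln(d|\Psi|^2).
\ee
The nonlinear term acts as a real potential $U=-b_k\ln(d|\Psi|^2)$. Its virial is $-\ev{v\,\partial_vU}=b_k\int v\,\partial_v|\Psi|^2\dd v=-b_k$, whatever the state. By the continuity equation it does work at the rate $-\int U\partial_\tau|\Psi|^2\dd v=-b_kS'$. Ehrenfest's theorem therefore gives the exact relations
\be\label{eq:mom}
X'=2Y,\quad Y'=P-\left(\omega^2-\frac{a''}{a}\right)X-b_k,\quad
P'=-2\left(\omega^2-\frac{a''}{a}\right)Y-2b_kS' .
\ee

We treat gravity semiclassically. As noted in \cite{GR}, the nonlinear equation follows from an action, which we write as
\be\label{eq:modeaction}
\mathcal A_k=\int\dd\tau\left[i\ev{\Psi|\partial_\tau\Psi}-\frac P2-\frac12\left(\omega^2-\frac{a''}{a}\right)X-b_k\big(S+\ev{\Psi|\Psi}\big)\right].
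\ee
We add the Einstein action $-3M^2\cV\int a'^2\dd\tau$ and vary $a$. The regulator is held fixed in this variation, which is automatic for $\kappa=0$. The result is the trace of Einstein's equations, $6M^2a''/a^3=\Theta$, where $\Theta=\rho-3p$. Each mode contributes
\be\label{eq:trace}
\cV a^4\Theta_k=-a\frac{\delta\mathcal A_k}{\delta a}=m^2a^2X-(Y-\cH X)' .
\ee
The arbitrary constant $d$ has dropped out. The nonlinearity enters only through its effect on the state.

The first integral of the trace equation is the Friedmann equation $3M^2H^2=\rho$, with $(a^4\rho)'=\cH a^4\Theta$. To find $\rho_k$, define
\be
\hat h=\tfrac12(\hat p-\cH v)^2+\tfrac12\omega^2v^2 .
\ee
Differentiating $\ev{\hat h}=P/2-\cH Y+(\cH^2+\omega^2)X/2$ with Eqs.~(\ref{eq:mom}), and using $a''/a=\cH'+\cH^2$, we get
\be
\ev{\hat h}'+b_kS'=\cH\left[m^2a^2X-(Y-\cH X)'\right].
\ee
It follows that
\be\label{eq:energy}
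\cV a^4\rho_k=\ev{\hat h}+\int b_k\,\dd S+\mathrm{const}.
\ee
For constant $b_k$ this is the energy functional of \cite{BBM}. The constant of integration contributes a density proportional to $a^{-4}$, which is part of the measured radiation density.

\section{The Inflaton Vacuum in Nonlinear Quantum Mechanics}

Our task is to evaluate Eq.~(\ref{eq:energy}) without knowing $\Psi$. We first remove the linear evolution with the Lewis--Riesenfeld, or lens, transformation \cite{LR,Carles}, which was considered for the logarithmic equation in \cite{CF}. Let
\be
u=(2\Omega)^{-1/2}e^{-i\theta},\qquad\theta'=\Omega,
\ee
be a normalized solution of $u''+(\omega^2-a''/a)u=0$. Put
\be
\Psi=\Omega^{1/4}\exp\left(-\frac{i\Omega'v^2}{4\Omega}+i\chi\right)\psi(y,\theta),
\qquad y=\sqrt\Omega\,v,\qquad \chi'=b_k\ln(d\sqrt\Omega).
\ee
Then Eq.~(\ref{eq:nlse}) becomes
\be\label{eq:lens}
i\partial_\theta\psi=\left[\tfrac12(\hat p_y^2+y^2)-\beta\ln|\psi|^2\right]\psi,\qquad\beta=b_k/\Omega .
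\ee
We describe $\psi$ by an occupation number, a pair amplitude and an entropy measured from that of the vacuum,
\begin{align}
N&=\tfrac12\ev{y^2+\hat p_y^2}-\tfrac12,\qquad
c=\tfrac12\ev{y^2-\hat p_y^2}+\tfrac i2\ev{y\hat p_y+\hat p_yy},\nonumber\\
\sigma&=-\int\dd y\,|\psi|^2\ln|\psi|^2-\tfrac12\ln(\pi e).
\end{align}
Note that $S=\sigma-\frac12\ln\Omega+\mathrm{const}$. For Eq.~(\ref{eq:lens}) the moment equations (\ref{eq:mom}) take the form
\be\label{eq:Nc}
\dot N=-\beta\dot\sigma,\qquad \dot c=-2ic-i\beta+\beta\dot\sigma ,
\ee
where a dot means $\dd/\dd\theta$.

As a check we recover the power spectrum. For a massless mode in de Sitter space, $\theta(0)-\theta(\tau)=x-\arctan x$ with $x=-k\tau$. If the mode starts in its ground state, then $N$ and $\beta\dot\sigma$ are of order $b^2$. Integrating Eq.~(\ref{eq:Nc}) to first order gives
\be\label{eq:pow}
\frac{\mathcal P}{\mathcal P_{b=0}}=1+2\,\mathrm{Re}\,c
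=1-\frac{2b}{k}\int_0^\infty\!\sin(2x-2\arctan x)\,\dd x
=1-\left[4e^{-2}\mathrm{Ei}(2)-1\right]\frac bk .
\ee
A convergence factor at large $x$ selects the initial ground state. The integrand is the imaginary part of $e^{2ix}[2/(1+ix)-1]$, and its second term gives $-1/2$. In the first term we rotate to $x=is$. The half residue at $s=1$ is real, and the principal value gives $2e^{-2}\mathrm{Ei}(2)$. The coefficient in Eq.~(\ref{eq:pow}) equals $1.682$, which is the closed form of the value $1.7$ found numerically in \cite{GR}.

We now turn to the massive field in the later Universe and stop expanding in $b$. Take an interval of conformal length $T$ that starts at a time $\tau_i$ in the radiation era and ends today. Write $\TV(g)=\int|g'|\dd\tau$ for the total variation over this interval, and define
\be
\cH_*=\max\{\sup\cH,\TV(\cH)\},\qquad \delta=\frac{5\cH_*}{\omega_i},\qquad \Gamma=4+25\,\cH_*T .
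\ee
We assume $\delta\leq0.01$; in our application $\delta<10^{-32}$. We need control of three things: the linear solution $u$, the entropy, and the departure of $N$ and $c$ from linear evolution.

In the variables $(\hat p_y,y)$ the quadratic form $2\hat h$ has the matrix
\be
\begin{pmatrix}\Omega&-\eta\\-\eta&(\eta^2+\omega^2)/\Omega\end{pmatrix},
\qquad\eta=\cH+\frac{\Omega'}{2\Omega}.
\ee
Its determinant is $\omega^2$, so its eigenvalues can be written $\omega e^{\pm2r}$ with $r\geq0$. Hence
\be\label{eq:h}
\ev{\hat h}=\omega\left[(N+\tfrac12)\cosh2r+\mathrm{Re}(e^{i\varphi}c)\sinh2r\right],\quad
\left|\ln\frac\Omega\omega\right|\leq2r,\quad|\eta|\leq\omega\sinh2r ,
\ee
where $r$ and the phase $\varphi$ depend only on $u$.

Choose $u'-\cH u=-i\omega u$ at $\tau_i$. Then $r(\tau_i)=0$, and $N_i$ is the usual occupation number at that time. The Bogoliubov amplitudes $A_\pm=[\omega u\pm i(u'-\cH u)]/\sqrt{2\omega}$ have moduli $\cosh r$ and $\sinh r$, and they obey the standard equations \cite{ZS}
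\be
A_\pm'=\mp i\omega A_\pm+\alpha\omega A_\mp,\qquad
\alpha=\cH\left(\frac{3}{2\omega}-\frac{k^2}{2\omega^3}\right).
\ee
These imply $(\sinh^2r)'=-\alpha\,[\mathrm{Im}(A_+A_-^*)]'$. We integrate by parts up to the time at which $r$ is largest and use $|A_+A_-^*|=\sinh r\cosh r$. This gives $\tanh r\leq\sup\alpha+\TV(\alpha)$ throughout the interval. The bracket in $\alpha$ is positive, decreases with time, and is at most $3/(2\omega_i)$. Therefore
\be\label{eq:r}
\tanh r\leq\frac{9\cH_*}{2\omega_i}\leq\delta .
\ee
In particular $r\leq1.01\delta$, $\sinh2r\leq2.01\delta$, $\cosh2r\leq1.01$ and $e^{2r}\leq1.03$. Eq.~(\ref{eq:h}) then gives $1/\Omega\leq1.03/\omega_i$ and $|(1/\Omega)'|=2|\eta-\cH|/\Omega\leq5\delta$. Since $b_k$ is monotonic in time and lies between $0$ and $b$,
\be\label{eq:eps}
\epsilon\equiv2\sup|\beta|+\TV(\beta)\leq\frac{3.09|b|}{\omega_i}+5|b|\delta T\leq\frac{\Gamma|b|}{\omega_i}.
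\ee

Next consider the entropy. A Gaussian has the largest entropy for a given second moment, and the position and momentum entropies add up to at least $\ln(\pi e)$ \cite{entropy}. These two facts give
\be
-\tfrac12\ln\big(2\ev{\hat p_y^2}\big)\leq\sigma\leq\tfrac12\ln\big(2\ev{y^2}\big).
\ee
The numbers $2\ev{y^2}$ and $2\ev{\hat p_y^2}$ have sum $4N+2$ and product at least $1$. Either of them, call it $\xi$, satisfies $\xi+1/\xi\leq4N+2$, or $\sinh^2(\frac12\ln\xi)\leq N$. Thus in every state
\be\label{eq:sigma}
|\sigma|\leq\sqrt N .
\ee

This inequality lets us bound the solutions of Eqs.~(\ref{eq:Nc}). Integrating the first of them by parts gives $|N-N_i|\leq\epsilon\sup\sqrt N$, and so
\be\label{eq:Nbound}
\sup\sqrt N\leq\nu\equiv\sqrt{N_i}+\epsilon,\qquad|N-N_i|\leq\epsilon\nu .
\ee
The second can be rewritten as
\be
\frac{\dd}{\dd\theta}\left\{e^{2i\theta}\left[c+\beta(\tfrac12-\sigma)\right]\right\}
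=e^{2i\theta}\left[\dot\beta(\tfrac12-\sigma)-2i\beta\sigma\right].
\ee
Because $\beta\,\dd\theta=b_k\dd\tau$, it yields
\be\label{eq:cbound}
\left|c-c_ie^{-2i(\theta-\theta_i)}\right|\leq\epsilon(\tfrac12+\nu)+2|b|T\nu .
\ee

Let $\rho_k^{\rm lin}$ be the density that the same initial state would have in linear quantum mechanics on the same background. In that theory $N=N_i$ and $c=c_ie^{-2i(\theta-\theta_i)}$. Subtracting it from Eq.~(\ref{eq:energy}) we obtain
\be\label{eq:split}
\cV a^4(\rho_k-\rho_k^{\rm lin})=-\frac12\int_{\tau_i}^\tau b_k\,\dd\ln\omega+R_k+\mathrm{const},
\ee
where
\be
R_k=\ev{\hat h}-\ev{\hat h}_{\rm lin}+\int_{\tau_i}^\tau b_k\,\dd\left(\sigma-\frac12\ln\frac\Omega\omega\right).
\ee
We bound the difference of expectation values with Eqs.~(\ref{eq:h}), (\ref{eq:Nbound}) and (\ref{eq:cbound}), and integrate the last term by parts:
\begin{align}
|R_k|&\leq\omega\left\{1.01\,\epsilon\nu+2.01\,\delta\left[\epsilon(\tfrac12+\nu)+2|b|T\nu\right]\right\}+2|b|(\nu+1.01\delta)\nonumber\\
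&\leq2\Gamma|b|\frac{\omega}{\omega_i}(\nu+\delta)
\leq2\Gamma|b|\frac{\omega}{\omega_i}\left(\sqrt{N_i}+\frac K{\omega_i}\right),
\qquad K=5\cH_*+\Gamma|b| .\label{eq:Rk}
\end{align}

It remains to add up the modes in a large box. Only $k<2\Lambda$ contributes. For these modes $\omega\leq\sqrt5\Lambda$, $\omega_i\geq k$ and $\cV^{-1}\sum k^{-2}=\Lambda/\pi^2$. Let $n=\cV^{-1}\sum N_i$ be their initial comoving number density, and apply the Cauchy--Schwarz inequality to the sum of $\sqrt{N_i}/k$. In the main term of Eq.~(\ref{eq:split}) use $\dd\ln\omega=(m^2a^2/\omega^2)\dd\ln a$ and move the lower limit to $a=0$, which changes only the constant. The density of the field is then
\be\label{eq:main}
\rho_\phi=\rho^{\rm lin}+\frac{\rm const}{a^4}+\rho_b+\rho_R,\qquad
\rho_b(a)=-\frac ba\int_0^1x^2\,W(xa)\,\dd x ,
\ee
with
\be\label{eq:W}
W(a)=\frac12\int\frac{\dd^3q}{(2\pi)^3}\,f\!\left(\frac{qa^{1-\kappa}}{\Lambda}\right)\frac{m^2}{q^2+m^2}
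\ee
and
\be\label{eq:rem}
|\rho_R|\leq\frac{2\Gamma|b|\Lambda}{a^4}\left(\sqrt{n\Lambda}+K\Lambda\right).
\ee

The term $\rho_b$ does not depend on the state. Its origin is the $-b_k$ in the virial equation, which lowers the variance of every mode by about $b_k/(2\omega^2)$. All modes contribute with the same sign, so there are no cancellations among them. For a physical cutoff $W$ is constant and $\rho_b=-bW/(3a)$, a fluid with equation of state $w=-2/3$.

For every cutoff of the form (\ref{eq:cut}), $W$ is nonincreasing in $a$. Keeping only $q\leq\Lambda$, we find for $a\leq1$
\be\label{eq:W0}
W(a)\geq\frac{m^2}{4\pi^2}\left(\Lambda-m\arctan\frac\Lambda m\right)
\geq\frac{1-\pi/4}{4\pi^2}\,m^2\Lambda\geq\frac{m^2\Lambda}{184}.
\ee
Consequently, between any two redshifts $z_1>z_2\geq0$,
\be\label{eq:drift}
|\rho_b(z_1)-\rho_b(z_2)|\geq\frac{|b|\,m^2\Lambda}{552}\,(z_1-z_2).
\ee
The cosmological constant, whatever its value, cancels in this difference.

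\section{Limits on the Nonlinear Parameter}

We treat a comoving $b$ first and a constant $b$ afterwards.

After the usual renormalization, $\rho^{\rm lin}$ consists of a cosmological constant, ordinary particles and negligible curvature terms. We assume that, apart from $\rho_b$ and $\rho_R$, the Universe contains matter, radiation and a cosmological constant. Eq.~(\ref{eq:W}) bounds $|\rho_b|$ by a multiple of $a^{-2}$. It is thus a late time component, like spatial curvature, and we may use the standard microwave background calibration of the matter density and the sound horizon $r_d$.

Let $\rho_{100}=8.1\times10^{-11}\eV^4$ be the critical density for $H=100\ \mathrm{km\,s^{-1}Mpc^{-1}}$. Planck \cite{Planck} gives $r_d=147.09\pm0.26$ Mpc and a present matter density $(0.1430\pm0.0011)\rho_{100}$. The radial baryon acoustic oscillation measurements of DESI \cite{DESI} are
\be
\frac1{Hr_d}=8.63\pm0.10\quad(z_1=2.33),\qquad\frac1{Hr_d}=21.86\pm0.43\quad(z_2=0.51).
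\ee
By the Friedmann equation the total density fell by $(4.71\pm0.14)\rho_{100}$ between these redshifts. Matter and radiation account for $(4.79\pm0.04)\rho_{100}$. The difference is $(-0.08\pm0.15)\rho_{100}$. At two standard deviations, $\rho_b+\rho_R$ therefore changed by less than $0.4\,\rho_{100}$.

The remainder is negligible. Placing $\tau_i$ at $z=10^5$ gives $\cH_*\simeq10^3H_0$, $T\simeq3.2/H_0$ and $\Gamma<10^5$. Real quanta contribute at most $\rho_c/m$ to $n$, where $\rho_c\simeq3.7\times10^{-11}\eV^4$ is the critical density. The adiabatic vacuum adds a term of order $\cH_*^2\Lambda$, whose effect is no larger than that of $K$. Take $m\geq1$ GeV, any $\Lambda\leq M$, and $|b|\leq10^{-30}$ eV, a range much wider than the power spectrum allows. Then Eq.~(\ref{eq:rem}), added over the two redshifts, is less than $10^{-4}$ of the right side of Eq.~(\ref{eq:drift}).

We conclude that $|b|m^2\Lambda\leq552\times0.4\,\rho_{100}/1.82$, up to this small correction. Rounding upward,
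\be\label{eq:limit}
|b|\leq\frac{10^{-8}\eV^4}{m^2\Lambda}\leq10^{-35}\left(\frac{\rm GeV}{m}\right)^3\eV .
\ee
This holds for either sign of $b$, and it improves on \cite{GR} for any inflaton heavier than 4 GeV. For $m=3\times10^{13}$ GeV,
\be\label{eq:bnow}
|b|\leq4\times10^{-76}\eV .
\ee
By Eq.~(\ref{eq:pow}), the relative change in the power spectrum is then below $10^{-42}$ for all $k\geq H_0$. If $b$ is universal, as intended in \cite{BBM}, inflation is not needed at all. The Higgs mass in Eq.~(\ref{eq:limit}) gives $5\times10^{-42}$ eV, although this figure is only an estimate because it ignores the interactions of the Higgs field.

Is the limit an artifact of the cutoff? We have already allowed any profile $f$ and any $\kappa$ between $0$ and $1$. One might instead discard the linear divergence in $W$, as dimensional regularization does. What remains is $W=-m^3/(8\pi)$, or $\rho_b=bm^3/(24\pi a)$, and Eq.~(\ref{eq:bnow}) becomes seven times stronger.

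One might also take the logarithm of the probability density of $\phi_k$ rather than $v_k$. This replaces $d$ by $da$ in Eq.~(\ref{eq:modeaction}) and adds $-b_k$ to Eq.~(\ref{eq:trace}). By Eqs.~(\ref{eq:mom}), the result is the trace of the ordinary stress tensor of the linear theory. The factor $m^2/(q^2+m^2)$ in Eq.~(\ref{eq:W}) then increases by $2$, so with a physical cutoff the limit again tightens.

The limit can be evaded by adding a new fluid, or a noncovariant counterterm, with density $-\rho_b(a)$. The model of \cite{GR} has no such term. At $b=3\times10^{-37}$ eV it would have to cancel $\rho_b$ to about one part in $10^{39}$. The power spectrum limit carries a similar proviso, since a feature in the inflaton potential could mask its signal.

Now suppose that $b>0$ is a true physical constant, as originally proposed in \cite{BBM}. The analysis of \cite{GR} gives no limit on such a constant. Nor does Eq.~(\ref{eq:drift}), because the shift of the vacuum can now be constant in time. It need not be constant in space, however. The parameter $b$ multiplies the logarithm of the whole wavefunction and so refers to one global time, while clocks run at different rates in different places.

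Consider a weak static field with $g_{tt}=-e^{2\Phi}$ and $\Phi\to0$ far from the source. We make the additional assumption that the nonlinear equation holds on the static slices. We work to first order in $b/m$ and to leading order in gradients, whose scale is astronomical compared with $1/m$.

Expand $\phi$ in normal modes $e_j(\mathbf x)$ of frequency $\omega_j$, orthonormal with weight $e^{-\Phi}$ times the proper volume element. Let $E_q=\sqrt{q^2+m^2}$ and $b_j=bf(\omega_j/E_\Lambda)$. The Gaussian ground state \cite{BBM,GR} of each mode has variance
\be
X_j=\frac{1}{2\big(b_j+\sqrt{b_j^2+\omega_j^2}\big)}=\frac1{2\omega_j}-\frac{b_j}{2\omega_j^2}+O\!\left(\frac{b^2}{\omega_j^3}\right).
\ee
The covariant form of Eq.~(\ref{eq:trace}) is $\Theta=m^2\ev{\phi^2}+\frac12\Box\ev{\phi^2}$, whose last term is of higher order in gradients. The local density of states gives $\sum_jF(\omega_j)e_j^2=e^{\Phi}\int F(e^\Phi E_q)\,\dd^3q/(2\pi)^3$ at leading order. The trace is therefore shifted by
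\be\label{eq:static}
\Theta_b(\Phi)=-\frac b2\,e^{-\Phi}\int\frac{\dd^3q}{(2\pi)^3}\,f\!\left(\frac{e^\Phi E_q}{E_\Lambda}\right)\frac{m^2}{E_q^2},
\qquad\left.\frac{\dd\Theta_b}{\dd\Phi}\right|_{0}\geq\frac{b\,m^2\Lambda}{184}.
\ee
The inequality follows from $f'\leq0$ and Eq.~(\ref{eq:W0}).

Let $\rho_v$ and $p_v$ be the total density and pressure of the vacuum, including the cosmological constant. At leading order in gradients there is no preferred direction, so the stress is isotropic. Einstein's equations require it to be conserved, which means $\dd p_v/\dd\Phi=-(\rho_v+p_v)$. The vacuum enters Poisson's equation through $\rho_v+3p_v=\Theta_b+6p_v+\mathrm{const}$. Expanding this source about $\Phi=0$ gives
\be\label{eq:yukawa}
\left(\nabla^2-\frac1{\ell^2}\right)\Phi=\frac{\rho_{\rm matter}+(\rho_v+3p_v)_0}{2M^2},\qquad
\frac{2M^2}{\ell^2}=\left.\frac{\dd\Theta_b}{\dd\Phi}\right|_0-6(\rho_v+p_v)_0 .
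\ee
The ambient values, marked by the subscript $0$, are at most of order $\rho_c$, since otherwise they would control the expansion of the Universe. They are negligible on the scales used below. Gravity thus acquires a Yukawa range $\ell$, and
\be
b\lesssim\frac{368\,M^2}{\ell^2m^2\Lambda}.
\ee
Planetary ephemerides require $\ell>1.2\times10^{15}$ km \cite{Mariani}. Hence $b\lesssim6\times10^{7}\eV^4/m^3$, and for the Starobinsky inflaton
\be\label{eq:bconst}
b\lesssim2\times10^{-60}\eV .
\ee
The more model dependent cluster limit $\ell>9.1\times10^{19}$ km \cite{Desai} would lower this to $4\times10^{-70}$ eV. If the field and particle parameters are identified, as in \cite{GR}, Eq.~(\ref{eq:bconst}) lies 45 orders of magnitude below the neutron limit. It is less general than Eq.~(\ref{eq:bnow}): it is a leading order result for the ground state, and a theory formulated on slices of spatially constant lapse would escape it.

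\section{Summary and Conclusion}

A logarithmic term in the Schr\"odinger equation shifts the variance of every mode of a field in the same direction. For a massive field these shifts add up to a source of gravity. When $b$ is comoving the source changes with time, and Eqs.~(\ref{eq:main})--(\ref{eq:rem}) determine it for arbitrary mode wavefunctions. The recent expansion history then lowers the limit on $b$ from $3\times10^{-37}$ eV to $4\times10^{-76}$ eV for the Starobinsky inflaton. This conclusion assumes semiclassical gravity, a nonlinearity that persists up to the mass of the field, and the absence of a tuned cancellation. When $b$ is constant and the equation holds on static slices, the source varies with position instead, and planetary motion gives $b\lesssim2\times10^{-60}$ eV. Under these assumptions the nonlinearity is far too small to leave a trace in the microwave background, and the gravity of the present vacuum is the sharper test.

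\end{document}
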